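# The exponential–factorial gap for oligomorphic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_n$ be the number of orbits of an oligomorphic permutation group on $n$-element sets. We prove that either $f_n^{1/n}$ converges to a finite limit, or $f_n\ge (cn/\log^2 n)^n$ for some $c>0$ and all large $n$. The lower bound is optimal up to $c$. The first case occurs exactly when the finite subsets are well-quasi-ordered, and exactly when the associated structure is monadically NIP. This answers a question of Macpherson and proves a conjecture of Braunfeld and Laskowski.

## 1. Introduction

The *profile* of a relational structure counts its $n$-element substructures up to isomorphism. Boudabbous and Pouzet [5] proved that the profile of a tournament is polynomial or at least exponential, and found the decomposition responsible for this jump. We establish the jump from exponential to factorial growth for the orbital profiles studied by Cameron [8].

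A permutation group $H$ on an infinite set is *oligomorphic* if it has finitely many orbits on $n$-tuples for each $n$. Its *canonical structure* $M$ has one relation for each orbit on tuples. The profile $f_n$ of $M$ counts the orbits of $H$ on $n$-sets. For finite sets write $A\le A'$ if $hA\subseteq A'$ for some $h\in H$. If the points carry labels from a quasi-order, we also require that $h$ not decrease labels. For $H$ the automorphism group of a homogeneous structure, this is the embeddability order on its age.

A structure is *monadically NIP* if no expansion of a model of its theory by unary predicates has the independence property. We abbreviate well-quasi-ordered to *wqo*.

**Theorem 1.** *For an oligomorphic group the following are equivalent.*

1. *$M$ is monadically NIP.*
2. *$f_n\le c^n$ for some constant $c$.*
3. *The finite subsets are wqo.*
4. *For every wqo $Q$, the $Q$-labelled finite subsets are wqo.*

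**Theorem 2.** *If these conditions hold, then $\lim f_n^{1/n}$ exists. If they fail, then $f_n\ge (cn/\log^2 n)^n$ for some $c>0$ and all large $n$. This bound is best possible up to $c$.*

**Previous results.** Macpherson [12, Question 2.2.7] asked about the equivalence of (2) and (3). The equivalence of (1)–(3) is Conjecture 1 of Braunfeld and Laskowski [7], and (1)⇒(2) is still described as conjectural in [2]. The following were known.

- The failure of (1) forces $f_n\ge\lfloor n/k\rfloor!$ for some $k$ and large $n$, so (2)⇒(1) [7]. A weak form of (3)⇒(1) announced there was withdrawn in the corrected version.
- Braunfeld [6] proved (1)⇔(2) for stable structures.
- Bonnet et al. [4] proved an exponential–factorial gap, governed by monadic NIP, for ordered structures in a finite binary language.
- Falque and Thiéry [11] classified the groups of polynomial growth. Building on Simon [15], Bodor [3] classified those of growth below $2^n/\mathrm{poly}(n)$, and showed that $\lim f_n^{1/n}$ exists for them. The existence of this limit in general is one of Cameron's smoothness questions [8].
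- For hereditary graph classes, labelled wqo has recently been related to monadic NIP and clique-width [9, 10].

The implications (1)⇒(2), (1)⇒(4) and (3)⇒(1), and Theorem 2, are new in this generality. We assume neither stability, nor a definable order, nor a bound on arities.

**Method.** We show that boundedly many terms of an indiscernible sequence cut the whole structure into parts that can be moved independently. The bounded-boundary recursion familiar from tree-width then gives a Catalan bound. For (4) we iterate the minimal bad sequence argument of Nash-Williams [13], as in the proof of Friedman's gap theorem [16]. The cones of Section 4 are analogues of the forking classes of Baldwin and Shelah [1].

## 2. Preliminaries

The theory $T$ of $M$ is $\omega$-categorical, and its types correspond to the orbits of $H$. We may therefore work in a monster model $\mathbb M$, with $G=\mathrm{Aut}(\mathbb M)$. The letters $A,\dots,F$ denote finite sets, barred letters denote finite tuples, and juxtaposition denotes union.

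For a small set $S$, let $G_S$ be its pointwise stabilizer. Let $G_S^0\trianglelefteq G_S$ be generated by the groups $G_N$, for small models $N\supseteq S$. Write $\bar c\sim_S\bar c'$ if the tuples are in the same $G_S^0$-orbit, that is, have the same Lascar strong type. A restriction of an element of $G_S^0$ is an *$S$-strong map*.

We use the following standard facts. The relation $\sim_S$ is generated by the pairs that lie in a common $S$-indiscernible sequence. For finite $B$, the relation $\sim_B$ on $n$-tuples is bounded and, by $\omega$-categoricity, definable. So it has finitely many classes. Every model of $T$ is $\omega$-saturated.

An *$S$-sequence* is an $S$-indiscernible sequence of finite tuples, indexed by a dense linear order without endpoints. Its *entries* are the coordinates of its terms. An element $c$ *breaks* an $\varnothing$-sequence $I$ if $I$ is not indiscernible over $c$. Let $X(I)$ be the set of elements that break $I$.

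**Fact** ([7, Theorem 1.1], corrected version). *If $T$ is monadically NIP, then it has endless indiscernible triviality and is dp-minimal. Thus, for $\varnothing$-sequences $I,J$:*

- **(Tr)** *$I$ is indiscernible over $\mathbb M\setminus X(I)$.*
- **(Dp)** *If no entry of either sequence breaks the other, then $X(I)\cap X(J)=\varnothing$.*

*If $T$ is not monadically NIP, then it admits coding on tuples: there are a formula $\varphi$, tuples $\bar e,\bar a_i,\bar b_j$ and elements $c_{ij}$, for $i,j\in\mathbb Q$, such that*
$$\varphi(\bar a_i,\bar b_j,c_{i'j'},\bar e)\iff (i,j)=(i',j').\tag{2.1}$$

**In Sections 3–8, $T$ is monadically NIP.**

## 3. Components

Write $I_U$ for the restriction of $I$ to an open interval $U$. By (Dp),
$$U\cap V=\varnothing\ \Longrightarrow\ X(I_U)\cap X(I_V)=\varnothing.\tag{3.1}$$
We also have
$$U\cap V\ne\varnothing\ \Longrightarrow\ X(I_{U\cup V})=X(I_U)\cup X(I_V).\tag{3.2}$$
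Indeed, suppose $c$ breaks neither part. By (Tr), $I_U$ is indiscernible over $c$ and the terms outside $U$. So any increasing tuple from $I_{U\cup V}$ can be moved into $I_V$ without changing its type over $c$.

**Lemma 3.1.** *Suppose $c$ breaks a $B$-sequence $K$.*

(a) *Some entry of $K$ breaks a $B$-sequence of singletons containing $c$.*

(b) *$c$ breaks one of the coordinate sequences of $K$.*

*Proof.* We may assume $K$ is indexed by $\mathbb Q$. Choose a finite piece $\bar d$ of $K$ and a formula $\psi$ such that $\psi(c,\bar d)$ holds and says that two increasing subtuples of $\bar d$ disagree on some formula over $c$.

Order automorphisms of $\mathbb Q$ are induced by elements of $G_B$. Use them to obtain images $(c_n,\bar d_n)_{n<\omega}$ of $(c,\bar d)$, with the $\bar d_n$ in successive disjoint open intervals of $K$. By (3.1), $\psi(c_n,\bar d_{n'})$ holds exactly when $n=n'$.

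By Ramsey's theorem and compactness, extract a $B$-sequence $(c'_t,\bar d'_t)_{t\in\mathbb Q}$ with $(c'_0,\bar d'_0)=(c,\bar d)$. Then $(c'_t)$ is not indiscernible over $\bar d$. By (Tr), some entry $d$ of $\bar d$ breaks it. This proves (a).

If (b) fails, no $c_n$ breaks a coordinate sequence. By (Tr), the entries $d_n$ corresponding to $d$ all have the same type over $\{c_n:n<\omega\}$. So the entries $d'_t$ all have the same type over $\{c'_s:s\in\mathbb Q\}$. Two increasing tuples from $(c'_s)$ of equal length have the same type over $d'_t$ for large $t$, and hence over $d$. This is a contradiction. ∎

Call $Z\subseteq\mathbb M$ *$B$-closed* if it is a union of $\sim_B$-classes and $X(K)\subseteq Z$ for every $B$-sequence $K$ with entries in $Z$. Call $Z$ *free over $E$* if, for all tuples $\bar c,\bar c'$ in $Z$ and $\bar d$ in $\mathbb M\setminus Z$,
$$\bar c\sim_E\bar c'\ \Longrightarrow\ \bar c\sim_{E\bar d}\bar c'.$$

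**Lemma 3.2.**

(a) *The $B$-closed sets form a finite Boolean algebra. Its atoms are called the* $B$-components. *Each element of $B$ forms a singleton component.*

(b) *The component containing a $\sim_B$-class $P$ is $P\cup\bigcup_K X(K)$, where $K$ ranges over the $B$-sequences with entries in $P$.*

(c) *A $B$-closed set is $E$-closed and free over $E$, for every $E\supseteq B$.*

(d) *A $B$-component disjoint from $B'$ is contained in a $B'$-component.*

*Proof.* (a) Only closure under complements needs an argument. Let $Z$ be closed, and suppose $c\in Z$ breaks a $B$-sequence $K$ with entries outside $Z$. By Lemma 3.1(a), an entry of $K$ breaks a $B$-sequence in $Z$. That entry then lies in $Z$, a contradiction.

(b) The stated set $Z$ lies in every closed set containing $P$. So it suffices to show that its complement is closed. Let $K'$ be a $B$-sequence with entries outside $Z$. By Lemma 3.1(a), no element of $P$ breaks $K'$. Then (Dp) gives $X(K')\cap X(K)=\varnothing$ for every $B$-sequence $K$ in $P$. Thus $X(K')$ misses $Z$.

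(c) The first assertion is immediate. A chain of $E$-sequences linking $\bar c$ to $\bar c'$ stays in the closed set. By (Tr), it remains indiscernible over $E\bar d$.

(d) Let $W$ be the component and let $Z$ be $B'$-closed. By (c), $Z\cap W$ is a union of $\sim_B$-classes. By (Tr), every $B$-sequence in $W$ is a $B'$-sequence. Hence $Z\cap W$ is $B$-closed, so it is empty or equal to $W$. ∎

## 4. Lines and stars

A nonconstant indiscernible sequence of singletons $(a_t)_{t\in\mathbb R}$ is a *star* if it is totally indiscernible, and a *line* otherwise.

**Lemma 4.1.** *For every line $I$ there is $m$ with the following property. If $F$ consists of $m$ terms before $a_t$ and $m$ terms after it, then the $F$-component of $a_t$ contains no term lying before all of $F$ or after all of $F$.*

*Proof.* The element $a_t$ breaks $(a_s)_{s\ne t}$. Otherwise a term could be moved past $a_t$ without changing any type, so types would be invariant under adjacent transpositions. Choose $m$ so that the breaking is witnessed by $m-1$ terms on each side.

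Given $F$, let $U$ be an open interval containing $t$ and the indices of the inner $2m-2$ terms of $F$, whose closure omits the two outer indices. The $\sim_F$-class $P$ of $a_t$ lies in $X(I_U)$.

Let $a_v$ lie after all of $F$; the other case is symmetric. Take an open interval $V$, disjoint from $U$, containing $v$ and the index of the last term $b$ of $F$. By (3.1) and (Tr), $I_V$ is indiscernible over $P$. So $a_v\notin P$, and $a_v$ and $b$ have the same type over $P$. Since $b$ breaks no $F$-sequence in $P$, neither does $a_v$. Apply Lemma 3.2(b). ∎

**Lemma 4.2.** *Let $D$ consist of four terms of a star $I$. There is a $G_D^0$-invariant family of pairwise disjoint subsets of $\mathbb M\setminus D$, called* cones, *such that:*

(a) *the other terms of $I$ lie in distinct cones;*

(b) *for each cone $Y$, the set $\mathbb M\setminus Y$ is free over every $E$ with $D\subseteq E\subseteq\mathbb M\setminus Y$;*

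(c) *the cone containing a term $a$ of $I$ is $Da$-closed.*

*Proof.* Let $p$ be the global average type of $I$. Since $T$ is NIP, $p$ is generically stable [14, Chapter 2]. Its Morley sequences over any model over which it is invariant are totally indiscernible over that model. Moreover, $I$ together with a Morley sequence of $p$ over $I$ is totally indiscernible.

*Step 1: if $K$ is a $D$-sequence and $a\models p|DK$, then $a$ does not break $K$.*

Suppose it does. By Lemma 3.1(b), we may assume $K$ consists of singletons. Let $K_1$ be the union of the segments $K_{<t}$ not broken by $a$. Let $K_0$ consist of the first remaining term, if there is one, and let $K_2$ be the rest. Then $a$ does not break $K_1$, and by (3.1) it does not break $K_2$.

Using a Morley sequence of $p$ over $IK$, form four disjoint $\mathbb Q$-indexed sequences $I_b$, for $b\in D$, each consisting of $b$ and terms of that Morley sequence. By (Dp), the sets $X(I_b)$ are pairwise disjoint. Each meets $K$, by (Tr), because $b$ does not break $K$ whereas the other terms of $I_b$ do.

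By (Tr), both $K_1$ and $K_2$ are indiscernible over $I_b$. So $X(I_b)\cap K$ is a union of some of $K_0,K_1,K_2$. There cannot be four disjoint nonempty sets of this form.

In particular, $p$ is $G_D^0$-invariant.

*Step 2: the cones.* For a small set $S\supseteq D$, call $a$ *generic over $S$* if $a\models p|N$ for some model $N\supseteq S$. By invariance, these elements form one $\sim_S$-class. For $a$ generic over $D$, put
$$Y(a)=\{c: a\text{ is not generic over }Dc\}.$$
This set contains $a$ and misses $D$.

Let $N\supseteq Da$ be a model and $J$ a $\mathbb Q$-indexed Morley sequence of $p$ over $N$. Obtain $J_a$ by inserting $a$ at an irrational cut. For $D\subseteq S\subseteq N$, the element $a$ is generic over $S$ if and only if $J_a$ is indiscernible over $S$. The backward implication is clear. For the forward one, let $a\models p|N'$ with $N'\supseteq S$. We may take $J$ to be Morley over $NN'$ without changing its type over $N$. Then $J_a$ is a permuted Morley sequence over $N'$.

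By (Tr), it follows that $Y(a)\cap N=X(J_a)\cap N$, and that $a$ is generic over every small $S\supseteq D$ disjoint from $Y(a)$.

Let $K$ be a $D$-sequence with entries outside $Y(a)$, and take $N\supseteq K$. No entry of $K$ breaks $J_a$. By Step 1, no term of $J_a$ breaks $K$. As $N$ is arbitrary, (Dp) gives
$$X(K)\cap Y(a)=\varnothing.\tag{4.1}$$
Thus the complement of $Y(a)$ is $Da$-closed, and so is $Y(a)$.

For (b), let $\bar d\sim_E\bar d'$ lie outside $Y(a)$. Choose a model $N'\supseteq E\bar d\bar d'$ with $a\models p|N'$. It misses $Y(a)$. By $\omega$-saturation, it contains a chain of countable $E$-sequences linking $\bar d$ to $\bar d'$. By (4.1) and (Tr), these remain indiscernible over $E\cup Y(a)$.

*Step 3: disjointness.* Let $a,a'$ be generic over $D$. If $a$ is generic over $Da'$, then $a',a$ begin a Morley sequence over some model containing $D$. Hence $\{a,a'\}\cup J$ is totally indiscernible, for $J$ Morley over any model containing $Daa'$. Split $J$ in two, and insert $a$ in one half and $a'$ in the other. Then (Dp) gives $Y(a)\cap Y(a')=\varnothing$.

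This applies to distinct terms $a,a'$ of $I$ outside $D$. Indeed, $I\setminus Da'$ together with a Morley sequence over a model containing $I$ is indiscernible over $Da'$.

It remains to consider the case $a'\in Y(a)$ and $a\in Y(a')$. Suppose $c\in Y(a')\setminus Y(a)$. Choose $\sigma\in G_D^0$ with $\sigma a'$ generic over $Daa'$. Then $\sigma c\in Y(\sigma a')$ lies outside both $Y(a)$ and $Y(a')$. By (b), $c\sim_{Da'}\sigma c$, which is impossible since $Y(a')$ is $Da'$-closed. So $Y(a')\subseteq Y(a)$, and equality follows by symmetry. ∎

## 5. The exponential bound

**Proposition 5.1.** *There is $\kappa$ such that, whenever $|B|=\kappa$, there are a partition $\mathbb M=Z_1\sqcup Z_2$ and proper subsets $B_1,B_2\subsetneq B$ with $B\cap Z_i\subseteq B_i$ and $Z_i$ free over $B_i$.*

*Proof.* Consider finite sets of two kinds:

- sets $Faa'$, where $a,a'\notin F$ lie in different $F$-components;
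- sets $Daa'$ of six terms of a star.

Being of either kind depends only on the type, and all types are isolated. Every line or star contains such a set, by Lemma 4.1. By Ramsey's theorem and compactness, there is $\kappa$ such that every set $B$ of size $\kappa$ contains one.

For the first kind, let $Z_1$ be the $F$-component of $a$, and put $B_i=F\cup(B\cap Z_i)$. For the second, let $Z_1$ be the cone of $a$, and put $B_i=D\cup(B\cap Z_i)$. In both cases $a'\notin B_1$ and $a\notin B_2$. Freeness follows from Lemmas 3.2(c) and 4.2. ∎

**Proof of (1)⇒(2).** Let $g(n)$ be the maximum, over $|B|<\kappa$, of the number of $G_B^0$-orbits on $n$-sets. It is finite because there are finitely many types of such $B$. Put $s=g(1)$.

Fix $B$ with $|B|<\kappa$. For $n\ge1$, every orbit has a representative $A\sqcup\{b\}$, where $b$ is one of at most $s$ fixed elements. If $|Bb|<\kappa$, there are at most $g(n-1)$ possibilities for the $G^0_{Bb}$-orbit of $A$.

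Otherwise apply Proposition 5.1 to $Bb$. By freeness, each of $A\cap Z_1$ and $A\cap Z_2$ can be moved while fixing $Bb$ and the other. So the $G^0_{Bb}$-orbit of $A$ is determined by the $G^0_{B_i}$-orbits of the sets $A\cap Z_i$. Hence
$$g(0)=1,\qquad g(n)\le s\sum_{i+j=n-1}g(i)g(j).$$
Comparison with the Catalan numbers gives $f_n\le g(n)\le(4s)^n$. ∎

## 6. Decompositions

We use two kinds of families $\mathcal Y$ of subsets of $\mathbb M$.

- A *cone system over $B$* is a $G_B^0$-invariant family of pairwise disjoint sets whose complements are free over $B$. A finite set $A$ is *$\mathcal Y$-prime* if no $Y\in\mathcal Y$ satisfies $1\le|A\cap Y|<|A|$.
- A *nest over $B$* is a $G_B$-invariant family of sets that are free over $B$, any two of which are disjoint or nested. A finite set $A$ is *$\mathcal Y$-prime* if no $Y\in\mathcal Y$ satisfies $2\le|A\cap Y|<|A|$.

Given a nest and a finite set $A$, let $A_i=A\cap Y_i$, for $1\le i\le r$, be the maximal nonempty traces different from $A$. The sets $Y_i$ are pairwise disjoint. Let $A_0$ be the rest of $A$, and choose $y_i\in A_i$. We call $A_0\cup\{y_1,\dots,y_r\}$ the *torso* of $A$. It is prime, because each proper trace on $A$ contains at most one point of the torso.

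**Lemma 6.1 (gluing).** *Let $f:A\to\mathbb M$ be a map.*

(a) *Let $Y,Y'$ belong to a cone system over $B$, with $A\cap Y\ne\varnothing$. Suppose $f$ maps $A\cap Y$ into $Y'$ and $A\setminus Y$ outside $Y'$, and both restrictions are $B$-strong. Then $f$ is $B$-strong.*

(b) *For a nest, with the notation above, let $Y'_1,\dots,Y'_r$ be pairwise disjoint members that miss $f(A_0)$. Suppose each $f|A_i$, for $i\ge1$, is a $B$-strong map into $Y_i'$. Suppose some $h\in G_B^0$ agrees with $f$ on $A_0$ and satisfies $hy_i\in Y_i'$ for all $i$. Then $f$ is $B$-strong.*

*Proof.* (a) We may assume $f$ is the identity on $A\cap Y$. Then $Y=Y'$, and freeness of the complement applies.

(b) We may assume $h$ is the identity, so that $Y_i$ and $Y_i'$ are nested. For each $i$ with $Y_i'\subseteq Y_i$ in turn, use freeness of $Y_i$ to move $A_i$ by $f$ while fixing the current positions of all other points of $A$. Now the $i$th piece lies in $Y_i'$ for every $i$. Use freeness of the sets $Y_i'$ to move the remaining pieces. ∎

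Call a component $W$ *shrinkable* if for each $y\in W$ there is $\tau\in G$ with $\tau W\subseteq W\setminus\{y\}$. By iteration, any finite set can be avoided in this way.

**Lemma 6.2.** *Let $I=(a_t)$ be a line, with $m$ as in Lemma 4.1. Suppose $B$ contains $m$ terms with negative indices and $m$ terms with indices in $(1,2)$, and no element of $B$ breaks $I_{(2,6)}$. Then some nest over $B$ has a member containing $a_4,a_5$ but not $a_3$. Moreover, $a_4$ lies in a shrinkable $E$-component for some $E\subseteq B$.*

*Proof.* Put $L=I_{(0,6)}$ and $C=B\setminus X(L)$. Then $L$ is a $C$-sequence, and $C$ contains the $m$ terms with negative indices.

A *block* is an increasing $m$-tuple of terms with indices in $(1,4)$. It is *late* if its indices lie in $(3,4)$. Let $\bar u_0\subseteq B$ be the given block in $(1,2)$. For a block $\bar u$, let $S(\bar u)$ and $W(\bar u)$ be the $C\bar u$-components of $a_1$ and $a_4$. They are distinct by Lemmas 4.1 and 3.2(c), and both miss $C$.

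The part $L_{<\bar u}$ of $L$ before $\bar u$ is a $C\bar u$-sequence. Hence
$$L_{<\bar u}\subseteq X(L_{<\bar u})\subseteq S(\bar u),\quad\text{and }L_{<\bar u}\text{ is indiscernible over }C\cup W(\bar u).\tag{6.1}$$
Likewise, the terms of $L$ after $\bar u$ lie in $W(\bar u)$. If a block $\bar w$ lies entirely before $\bar u$, then $C\bar w$ misses $W(\bar u)$. So $W(\bar u)\subseteq W(\bar w)$ by Lemma 3.2(d).

Let $Y$ be the union of the sets $W(\bar u)$ over late blocks. This union is directed. It contains $a_4,a_5$ and omits $a_3$. It also misses $B$, since $B\setminus C\subseteq X(I_{(0,3)})$ by (3.2). We show that the $G_B$-images of $Y$ form a nest.

*Freeness.* Let $\bar c\sim_B\bar c'$ lie in $Y$. Choose late blocks $\bar w$ before $\bar u$ with $\bar c\bar c'\subseteq W(\bar u)$. By (6.1), $\bar u_0$ and $\bar w$ have the same type over $C\bar c\bar c'$. Since $\bar c\sim_{C\bar u_0}\bar c'$, we get $\bar c\sim_{C\bar w}\bar c'$. Freeness of $W(\bar w)$ now gives $\bar c\sim_{B\bar d}\bar c'$ for every $\bar d$ outside $Y$.

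*Nesting.* Let $\sigma\in G_B$ and $y\in Y\cap\sigma Y$, and suppose $Y\not\subseteq\sigma Y$. Choose a late block $\bar u$ with $y\in W(\bar u)\not\subseteq\sigma Y$.

Given $z\in\sigma Y$, choose a late block $\bar v$ with $y,z\in\sigma W(\bar v)$. By pigeonhole among the terms with indices just above $3$, we may assume that all entries of $\sigma\bar v$ lie in one $C\bar u$-component. This component is $W(\bar u)$, since otherwise Lemma 3.2(d) would give $W(\bar u)\subseteq\sigma W(\bar v)$.

Thus $S(\bar u)$ misses $C\cup\sigma\bar v$. It meets $\sigma S(\bar v)$, as both contain $\bar u_0$. Therefore $S(\bar u)\subseteq\sigma S(\bar v)$. A late block $\bar w$ before $\bar u$ consequently misses $\sigma W(\bar v)$. Since $y$ lies in both $\sigma W(\bar v)$ and $W(\bar w)$, Lemma 3.2(d) gives $z\in\sigma W(\bar v)\subseteq W(\bar w)\subseteq Y$. So $\sigma Y\subseteq Y$.

*Shrinking.* Put $E=C\bar u_0$ and $W=W(\bar u_0)$. For a late block $\bar v$, the set $W(\bar v)\subseteq W$ is a $G$-image of $W$. Let $y\in W$, with $\sim_E$-class $P$, and suppose $P\subseteq W(\bar v)$. The term $a_2$ lies in $W\setminus W(\bar v)$, so by Lemma 3.2(b) it breaks an $E$-sequence in $P$. By (6.1), so does each entry of $\bar u_0\subseteq E$, which is impossible. Hence some $h\in G_E^0$ satisfies $y\notin hW(\bar v)\subseteq W$. ∎

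**Proposition 6.3.** *Let $b_0,b_1,\dots$ be distinct elements, and put $B_j=\{b_i:i<j\}$. For some $j$, a finite subset of $\{b_k:k\ge j\}$ is not prime for some cone system or nest over $B_j$. In the nest case, we may also require that some $b_k$, with $k\ge j$, lie in a shrinkable component over a subset of $B_j$.*

*Proof.* By Ramsey's theorem, pass to a subsequence in which, for all $n$ and $j$, all sufficiently late increasing $n$-tuples have the same type over $B_j$. These limit types define a line or star $J$, indiscernible over every $B_j$.

Suppose $J$ is a star. Take a tail in which all increasing $6$-tuples have the type of a tuple from $J$, and let $D$ be its first four terms. Any two later terms lie in distinct cones of a family given by Lemma 4.2. There are finitely many such families, since each is determined by a union of $\sim_D$-classes of pairs. By Ramsey's theorem, one family puts infinitely many later terms in distinct cones. Choose $B_j\supseteq D$. The cones missing $B_j$ form the required cone system.

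Suppose $J$ is a line, with $m$ as in Lemma 4.1. Take a tail in which all increasing $(4m+3)$-tuples have the type of an increasing tuple from $J$. Choose $2m$ terms of this tail and a set $B_j$ containing them. Then choose $2m+3$ much later terms that realize the limit type over $B_j$. The chosen terms lie on a line $I=(a_t)$ conjugate to $J$. We may index it so that the first $m$ have negative indices, the next $2m$ have indices in $(1,2)$, the next three are $a_3,a_4,a_5$, and the last $m$ have indices above $6$.

Let $F$ consist of the $2m$ later terms other than $a_3,a_4,a_5$, and let $Z$ be the $F$-component of $a_3$. It contains $X(I_{(2,6)})$. By Lemma 6.2, it suffices to show $Z\cap B_j=\varnothing$.

Take two copies $(F_1,e_1)$ and $(F_2,e_2)$ of $(F,a_3)$ in $J$, the first entirely before the second. Let $Z_i$ be the $F_i$-component of $e_i$. By Lemma 4.1, $Z_1$ misses $F_2$ and $Z_2$ misses $e_1$. So $Z_1\cap Z_2=\varnothing$ by Lemma 3.2(d). Both sets are conjugate to $Z$ over $B_j$, so both contain $Z\cap B_j$. Hence this intersection is empty. ∎

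A *class over $B$* is a family $\mathcal K$ of finite subsets of $\mathbb M\setminus B$, closed under subsets and under $G_B^0$. If $\{b\}\in\mathcal K$, then
$$\mathcal K/b=\{A:b\notin A,\ Ab\in\mathcal K\}$$
is a class over $Bb$.

**Lemma 6.4 (descent).** *Suppose certain pairs $(B,\mathcal K)$ are called bad, and every bad pair satisfies:*

(i) *$(Bb,\mathcal K/b)$ is bad for some $\{b\}\in\mathcal K$;*

(ii) *for each cone system or nest over $B$, the prime members of $\mathcal K$ form a bad class over $B$.*

*Then the class of all finite sets is not bad over $\varnothing$.*

*Proof.* Primeness is $G_B^0$-invariant and is decided by subsets of size at most three. So there are only finitely many notions of primeness over each $B$.

Suppose the class of all finite sets is bad. At stage $j$, use (ii) to impose all notions of primeness over $B_j$, obtaining a bad class $\mathcal K_j$. Then use (i) to choose $b_j$ and pass to $\mathcal K_j/b_j$. Every finite subset of $\{b_k:k\ge j\}$ belongs to $\mathcal K_j$. This contradicts Proposition 6.3. ∎

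## 7. Well-quasi-ordering

**Proof of (1)⇒(4).** Order labelled sets over $B$ by $B$-strong maps that do not decrease labels. Call $(B,\mathcal K)$ bad if, for some wqo $Q$, there is a *bad sequence* $(A^n)$ of $Q$-labelled members of $\mathcal K$, meaning that $A^n\not\le A^{n'}$ for all $n<n'$. We verify the hypotheses of Lemma 6.4.

(i) Choose a point in each $A^n$. Pass to a subsequence in which these points are $\sim_B$-equivalent and their labels are nondecreasing. After conjugating, they are all the same point $b$. The sets $A^n\setminus\{b\}$ form a bad sequence over $Bb$.

(ii) Choose a bad sequence by successively minimizing $|A^0|,|A^1|,\dots$. The set $R$ of labelled proper subsets of its terms is wqo. Otherwise take a bad sequence $C^k\subsetneq A^{n_k}$, and discard initial terms so that $n_0$ is least. Then $A^0,\dots,A^{n_0-1},C^0,C^1,\dots$ is bad, contradicting minimality.

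Consider a cone system. If infinitely many $A^n$ are not prime, split each of them by a cone into two members of $R$. Since $R\times R$ is wqo, Lemma 6.1(a) gives $A^n\le A^{n'}$ for some $n<n'$. So almost all $A^n$ are prime, as required.

Consider a nest. Label the torso of $A=A^n$ from the disjoint sum $Q\sqcup R$, which is wqo. The points of $A_0$ keep their labels, and $y_i$ receives the labelled set $A_i$. By Lemma 6.1(b), an embedding between two labelled torsos gives an embedding between the original labelled sets. Hence the torsos form a bad sequence of prime members of $\mathcal K$. ∎

The implication (4)⇒(3) is trivial.

## 8. Existence of the growth rate

We first show that finitely many parameters determine all strong types.

**Proposition 8.1.** *For every $B$ there is a finite $C\supseteq B$ such that each $g\in G_C$ is $B$-strong on every finite set.*

*Proof.* By naming constants, it suffices to treat $B=\varnothing$. Call a pair $(B,\mathcal K)$ good if there is a finite $C\supseteq B$ such that each $g\in G_C$ is $B$-strong on every member of $\mathcal K$. Call it bad otherwise. We verify the hypotheses of Lemma 6.4 in contrapositive form.

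(i) Suppose all pairs $(Bb,\mathcal K/b)$ are good. Let $C$ be the union of $B$ and their witnesses, for one $b$ from each relevant $\sim_B$-class. Every nonempty $A\in\mathcal K$ has a $G_B^0$-image containing one of these points, and each $g\in G_C$ is $B$-strong on that image. Since $g$ normalizes $G_B^0$, it is $B$-strong on $A$.

(ii) Suppose $C$ witnesses goodness for the prime members. Enlarge it to contain a representative of each $\sim_B$-class of pairs. Then each $g\in G_C$ preserves the given cone system or nest. We show by induction on $|A|$ that $g$ is $B$-strong on $A\in\mathcal K$, and may assume $A$ is not prime. For a cone system, apply Lemma 6.1(a) with $Y'=gY$. For a nest, $g$ is strong on the torso and, by induction, on each $A_i$. Apply Lemma 6.1(b) with $Y_i'=gY_i$. ∎

**Proof that $f_n^{1/n}$ converges.** Put $\rho=\limsup f_n^{1/n}$, which is finite by Section 5. We may assume $\rho>1$. Define the *rate* of a class over $B$ to be $\limsup k_n^{1/n}$, where $k_n$ counts the $G_B^0$-orbits of its $n$-element members. Each of the following operations preserves the property of having rate at least $\rho$.

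- Passing to $\mathcal K/b$ for a suitable $b$. This holds because there are finitely many $\sim_B$-classes of points.
- Restricting to the subsets of a suitable $B$-component. By freeness, the orbit of a set is determined by the orbits of its traces on the finitely many components.
- Restricting to the prime members for a cone system. By Lemma 6.1(a), the orbit of a set is determined by the orbit of its part outside the cones and the multiset of orbits of its nonempty traces. All these sets are prime. If $p_n$ counts the prime orbits, then $\sum k_nx^n$ is dominated by $(\sum p_nx^n)\prod_{n\ge1}(1-x^n)^{-p_n}$. For $0<x<1$, this converges whenever $\sum p_nx^n$ does.

Run the construction of Lemma 6.4 with these operations. We obtain points $b_j$ and classes $\mathcal K_j$ of rate at least $\rho$. The members of $\mathcal K_j$ lie in the $B_j$-component of $b_j$ and are prime for all cone systems over $B_j$. So the nest case of Proposition 6.3 occurs. For some $k$, all members of $\mathcal K_k$ therefore lie in a shrinkable $E$-component $W$, with $E\subseteq B_k$.

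Let $w_n$ count the $G_E^0$-orbits of $n$-subsets of $W$. Let $w_{n,d}$ count the orbits of pairs $(A,\bar c)$, where $A$ is such a subset and $\bar c\in\mathbb M^d$. For fixed $d$,
$$w_{n,d}\le(n+2)^{O(1)}w_{n+d}.\tag{8.1}$$
To see this, enlarge $A\cup(\bar c\cap W)$ to an $(n+d)$-subset of $W$, and mark the points outside $A$ and the entries of $\bar c$. By freeness, the entries outside $W$ contribute only their $\sim_E$-class.

Apply (8.1) with $\bar c$ enumerating the set given by Proposition 8.1 for $B_k$. The orbit of $(A,\bar c)$ determines the $G^0_{B_k}$-orbit of $A$. Hence $\limsup w_n^{1/n}\ge\rho$.

Now let $\bar c$, of length $d\ge1$, enumerate the set given by Proposition 8.1 for $E$. For each orbit representative $A\subseteq W$, fix $\tau\in G$ with $\tau W\subseteq W\setminus A$. Send a pair of representatives $(A,A')$ to $(A\cup\tau A',\tau\bar c)$. The group $G_{\bar c}$ preserves $W$ and every $G_E^0$-orbit of finite sets. So $\tau\bar c$ determines $\tau W$, and the orbit of the image pair determines both representatives. By (8.1),
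$$w_nw_{n'}\le(n+n'+2)^{O(1)}w_{n+n'+d}.$$

Thus $u_n=\log w_{n-d}\ge0$ satisfies $u_{x+y}\ge u_x+u_y-O(\log(x+y))$ for $x,y\ge d$. Repeated doubling gives $u_{2^ix}\ge2^i(u_x-O(\log 2x))$. Writing $n=qx+r$ with $d\le r<d+x$, and expanding $q$ in binary, gives
$$u_n\ge q\,(u_x-O(\log 2x))-O(\log^2n).$$
It follows that $\liminf u_n/n\ge\limsup u_x/x$. So $\liminf w_n^{1/n}\ge\rho$.

Finally, $w_n$ is at most the number of $G_{\bar c}$-orbits on $n$-sets. By marking points again, that number is at most $(n+2)^{O(1)}f_{n+d}$. Hence $\liminf f_n^{1/n}\ge\rho$. ∎

## 9. The other side of the gap

Now suppose $T$ is not monadically NIP, and take a configuration (2.1) with $k=|\bar a_i|+|\bar b_j|$ minimal. Call the indices $i$ *rows* and the indices $j$ *columns*. By the product Ramsey theorem and compactness, we may assume the configuration is *indiscernible*: the type over $\bar e$ of a tuple of its entries depends only on the coordinates used and on the order patterns of its rows and of its columns.

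The $c_{ij}$ are distinct, and both $\bar a_i$ and $\bar b_j$ are nonempty. By minimality none of their coordinates is constant, so each coordinate is injective in its index.

### The lower bound

Put $m=\lfloor n/\log n\rfloor$. Let $P$ consist of the entries of $\bar e$ and of $\bar a_i,\bar b_i$ for $i=1,\dots,m$. Then $p=|P|=O(n/\log n)$.

Complete $P$ to an $n$-set using elements $c_{ij}\notin P$ with $1\le i,j\le m$. By (2.1), different choices lie in different $G_P$-orbits. At most $n^p=e^{O(n)}$ of them lie in one $G$-orbit. Therefore
$$f_n\ge n^{-p}\binom{m^2-p}{n-p}\ge e^{-O(n)}\Big(\frac{n}{\log^2n}\Big)^n.$$
This also proves (2)⇒(1).

For sharpness, let $\mathrm{Sym}(\mathbb N)$ act on $2$-subsets. Then $f_n$ counts the graphs with $n$ edges and no isolated vertices, a problem going back to Lupanov. If a spanning forest has $x$ edges, the graph has at most $2x$ vertices. There are $e^{O(n)}$ such forests, and at most
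$$(2x^2)^{n-x}/(n-x)!\le e^{O(n)}(x^2/n)^{n-x}$$
choices for the other edges. Writing $x=yn/\log n$, we have for large $n$
$$(x^2/n)^{n-x}\le(n/\log^2n)^n\big(\max(1,y)^2e^{-y/2}\big)^n.$$
So $f_n\le e^{O(n)}(n/\log^2n)^n$. This group admits coding, using the edges of a complete bipartite graph with a pendant edge at each vertex. Theorem 2 is proved.

### An infinite antichain

For $n\ge2$, let $\Gamma_n$ be the subgraph of the square lattice induced on
$$\{(x,y)\in\mathbb Z^2\cap[0,n^2]^2:\ n\mid x\text{ or }n\mid y\}.$$
It is a subdivided grid, with girth $4n$ and tree-width at least $n$.

Order its vertices lexicographically. Assign to each vertex $v$ a set $R_v$ of $N$ rationals, with $R_v<R_w$ when $v<w$. Here $N$ is a large constant depending only on $k$ and $|\bar e|$. Call $(x,y)$ even or odd according to the parity of $x+y$. Let $A_n$ consist of the entries of:

- $\bar e$;
- $\bar a_i$ for $i\in R_u$ with $u$ even, and $\bar b_j$ for $j\in R_v$ with $v$ odd;
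- $c_{ij}$ for $(i,j)\in R_u\times R_v$, where $uv$ is an edge and $u$ is even.

For each element of $A_n$ fix one such description, its *name*. A name has at most two indices, each belonging to a vertex. Its *sort* records which coordinate of $\bar e$, $\bar a$ or $\bar b$ it is or, for $c_{ij}$, the direction $v-u$.

Suppose $g\in G$ maps $A_n$ into $A_{n'}$. For an edge $uv$ of $\Gamma_n$ and a *cell* $(i,j)\in R_u\times R_v$, consider the names in $A_{n'}$ of the entries of $g(\bar a_i,\bar b_j,c_{ij},\bar e)$. The four directions partition the edges of $\Gamma_n$ into matchings. Apply the product Ramsey theorem to these matchings in turn. For large $N$, we can shrink every $R_v$ in $\Gamma_n$ to three elements so that, on each edge:

> (H) The sorts of these names do not depend on the cell. For any two cells, all comparisons between their names' indices, and between the vertices of those indices, depend only on the order pattern of the two cells.

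Fix an edge, and number its three rows and its three columns $1,2,3$. Since the $c_{ij}$ are distinct, the name of $gc_{ij}$ has an index. Let $h(i,j)$ be the vertex of its first index. The vertex of a second index is a fixed translate of $h(i,j)$, so it is ordered in the same way.

**Claim 1.** *The function $h$ is constant.*

If $h(1,1)=h(2,2)$, then (H) gives $h(1,1)=h(3,3)=h(1,2)=h(2,1)$, and so $h$ is constant. The same holds if $h(1,2)=h(2,1)$.

Otherwise compare the signs of $h(2,2)-h(1,1)$ and $h(2,1)-h(1,2)$. Suppose they agree; if they differ, interchange rows and columns. By (H) and transitivity, the values of $h$ on different rows are strictly ordered according to the row. The same is then true of each index $\gamma(i,j)$ of $gc_{ij}$.

An index of $g\bar b_{j'}$ cannot lie weakly between $\gamma(i,j)$ and $\gamma(i,j')$. By (H) it would do so for every $i$, and these intervals are disjoint for different $i$. It follows from this and (H) that the names of
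$$g(\bar a_i,\bar b_{j'},c_{ij},\bar e)\quad\text{and}\quad g(\bar a_i,\bar b_j,c_{ij},\bar e)$$
have the same sorts and order pattern. So these tuples have the same type. For $j'\ne j$, this contradicts (2.1).

**Claim 2.** *The vertices of all indices of $g\bar a_i$ and $g\bar b_j$ lie in a subgraph of $\Gamma_{n'}$ of diameter at most $k+1$.*

Call one of the $k+1$ coordinates of $g(\bar a_i,\bar b_j,c_{ij})$ *stationary* if the vertices of its indices do not depend on the cell. Each stationary coordinate determines a vertex or an edge of $\Gamma_{n'}$. In the graph they form, let $Z$ be the connected component containing $h$. Call a coordinate *near* if it is stationary in $Z$, and *far* otherwise.

By (H), the comparison between the vertex of any index and a given vertex of $Z$ does not depend on the cell. In particular, no far coordinate has an index at a vertex of $Z$. So comparisons between near and far indices do not depend on the cells in which they are evaluated.

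Consequently, replacing the far coordinates of $(\bar a_i,\bar b_j)$ by those of $(\bar a_1,\bar b_1)$ does not change the type of $(\bar a_i,\bar b_j,c_{i'j'},\bar e)$. Treat these fixed coordinates as parameters. Then (2.1) holds for the remaining coordinates on the rows and columns $2,3$. By indiscernibility, it holds on all rows and columns above those numbered $1$. Minimality of $k$ shows that there are no far coordinates. This proves the claim.

For each vertex $v$ of $\Gamma_n$, take its least retained index $i$. Let $\pi(v)$ be the vertex of an index of the first coordinate of $g\bar a_i$ or $g\bar b_i$, according to the parity of $v$. The fibres of $\pi$ have size bounded in terms of $k$ and $N$, since boundedly many names involve any one vertex. By Claim 2, the images of adjacent vertices are joined by paths of length at most $k+1$.

Choose one such path for each edge of $\Gamma_n$. If $n'$ is sufficiently large in terms of $n$, their union is a tree, because $\Gamma_{n'}$ has girth $4n'$. Assign to each vertex of this tree the $\pi$-preimage of its ball of radius $k+1$ in the tree. This is a tree decomposition of $\Gamma_n$ whose width is bounded in terms of $k$ and $N$. For large $n$, no such decomposition exists.

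Hence $A_n\not\le A_{n'}$ whenever $n$ is large and $n'$ is sufficiently larger. Since $|A_n|\to\infty$, a sparse enough subsequence is an infinite antichain. This proves (3)⇒(1) and completes the proof of Theorem 1. ∎
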